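\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\title{Weyl's law for real analytic subelliptic Dirichlet problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Dirichlet eigenvalues of $\cL=-\dv(A\nabla)$ on a bounded open set $\Omega$, where $A\geq 0$ is real analytic and $\cL$ is subelliptic. For every subanalytic $\Omega$ we prove that the counting function satisfies
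\[ N(\lambda)\sim c_\Omega\,\lambda^{\vartheta/2}(\ln\lambda)^{d}, \]
with $c_\Omega>0$, $\vartheta$ rational and $d$ a non-negative integer. The operator need not be equiregular or comparable to a sum of squares, and the boundary may have characteristic points, corners, cusps and slits. On a closed analytic manifold, discreteness of the spectrum already implies such a law. The exponents are read off from the Fefferman--Phong integral, restricted to the subunit balls contained in $\Omega$. The unrestricted integral can give the wrong power of $\lambda$, even for a H\"ormander operator on a Euclidean ball.
\end{abstract}

\section{Introduction and main results}

Let $W$ be a real analytic manifold of dimension $n\geq2$ with a positive analytic density $dx$, for instance an open subset of $\R^n$. Let $A(x)$ be a smooth field of non-negative quadratic forms on $T_x^*W$, and put
\[ \cE(f)=\int_W\langle A\nabla f,\nabla f\rangle\,dx,\qquad \cL=-\dv(A\nabla). \]
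We say that $\cL$ is subelliptic if every point has a coordinate neighbourhood $U$ on which, for some $\varepsilon,C>0$,
\[ \|f\|_{H^\varepsilon}^2\leq C\big(\cE(f)+\|f\|_{L^2}^2\big)\qquad\forall f\in C_0^\infty(U). \leqno(S) \]
The basic example is $-\triangle_X=\sum_{i=1}^mX_i^*X_i$, where the vector fields $X_1,\ldots,X_m$ satisfy H\"ormander's bracket condition \cite{Hor}.

This paper concerns the eigenvalue problem
\begin{equation}\label{1-1}
\cL u=\lambda u\quad\mbox{in }\Omega,\qquad u\in H^1_{A,0}(\Omega).
\end{equation}
Here $\Omega\subset\subset W$ is a non-empty open set, and $H^1_{A,0}(\Omega)$ is the closure of $C_0^\infty(\Omega)$ for the norm $(\cE(f)+\|f\|_{L^2}^2)^{1/2}$. When $W$ is compact we allow $\Omega=W$. Under $(S)$, problem \eqref{1-1} has eigenvalues $0\leq\lambda_1\leq\lambda_2\leq\cdots\to\infty$ and an orthonormal basis of real eigenfunctions $\varphi_k$. We write $N(\lambda)=\#\{k:\lambda_k\leq\lambda\}$.

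For elliptic operators, Weyl's law gives $N(\lambda)\sim c\lambda^{n/2}$. M\'etivier \cite{Met} proved its analogue for equiregular H\"ormander operators, and Menikoff--Sj\"ostrand \cite{MS} treated a class of operators with symplectic double characteristics. For an arbitrary subelliptic $\cL$ on a closed manifold $\Omega=W$, Fefferman--Phong \cite{FP} obtained the order of magnitude
\begin{equation}\label{1-2}
N(\lambda)\approx\int_\Omega\frac{dx}{|\cB(x,\lambda^{-1/2})|},
\end{equation}
where $\cB(x,r)$ is the subunit ball (see Section \ref{S2}). Their estimate does not give an asymptotic equivalent of $N(\lambda)$.

Recent work has concentrated on non-equiregular sums of squares. On closed manifolds, Colin de Verdi\`ere--Hillairet--Tr\'elat \cite[Theorem II.2]{CHT} obtained $N(\lambda)\sim c\lambda^\gamma(\ln\lambda)^d$ for real analytic sub-Riemannian Laplacians. For the Dirichlet problem, Chen--Chen \cite{CC} found an asymptotic formula when the boundary is smooth and non-characteristic and the pointwise homogeneous dimension equals its maximum $\tilde\nu$ on a set of positive measure. Chen--Chen--Li \cite{CCL} determined the order of $N(\lambda)$ for homogeneous H\"ormander operators on domains containing the origin. They describe the validity of \eqref{1-2} for general Dirichlet problems as a long-standing open question.

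This gap also affects nonlinear problems. In their study of sign-changing solutions of $-\triangle_Xu=f(x,u)+g(x,u)$, Chen--Chen--Li--Liao \cite{CCLL} note that no general Weyl formula is available. They work instead with the hypothesis
\[ \lambda_k\geq Ck^{2/\vartheta}(\ln k)^{-\kappa}\quad\mbox{for large }k,\qquad n\leq\vartheta\leq\tilde\nu, \leqno(L) \]
and their range of admissible nonlinearities depends on $\vartheta$. The underlying question is the following. \emph{If the operator and the domain are given by analytic data, does the subelliptic Dirichlet problem always obey an exact Weyl law, and what determines its exponents?}

We answer it for all subanalytic open sets. This class contains every relatively compact open set described locally by finitely many analytic equations and inequalities, and so all domains with analytic or piecewise analytic boundary.

\begin{theorem}\label{thm1}
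Let $A$ be real analytic and satisfy $(S)$, and let $\Omega\subset\subset W$ be a non-empty subanalytic open set. Then there exist $c_\Omega>0$, a rational number $\vartheta\geq n$ and an integer $d\geq0$ such that
\begin{equation}\label{1-3}
N(\lambda)\sim c_\Omega\,\lambda^{\vartheta/2}(\ln\lambda)^d\qquad\mbox{as }\lambda\to+\infty.
\end{equation}
Moreover, the probability measures $N(\lambda)^{-1}\sum_{\lambda_k\leq\lambda}\varphi_k^2\,dx$ converge weakly on $\overline\Omega$.
\end{theorem}

On a closed manifold, the hypothesis $(S)$ is also necessary.

\begin{corollary}\label{cor1}
Let $W$ be closed and let $A\geq0$ be real analytic. If the Friedrichs extension of $\cL$ on $W$ has discrete spectrum, then $(S)$ holds, and so does \eqref{1-3}.
\end{corollary}

The second theorem identifies the exponents. Set
\[ \Omega_r=\{x\in\Omega:\cB(x,r)\subset\Omega\},\qquad V(r)=\int_{\Omega_r}\frac{dx}{|\cB(x,r)|}. \]

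\begin{theorem}\label{thm2}
Let $A$ be smooth and satisfy $(S)$, and let $\Omega$ be as in Theorem \ref{thm1}. There is $C>1$ such that, for all small $r>0$,
\begin{equation}\label{1-4}
C^{-1}V(Cr)\leq N(r^{-2})\leq CV(r/C).
\end{equation}
If $A$ is real analytic, then $V(r)\approx r^{-\vartheta}|\ln r|^d$, with $\vartheta$ and $d$ as in \eqref{1-3}.
\end{theorem}

\begin{remark}
One cannot replace $\Omega_r$ by $\Omega$. In Section \ref{S6} we give a H\"ormander operator on a Euclidean ball for which $N(\lambda)\sim c\lambda^{7/2}$, while the integral in \eqref{1-2} is at least $c\lambda^4$. Thus \eqref{1-2} is false for Dirichlet problems in general. We also give an operator covered by Theorem \ref{thm1} that is not comparable to any sum of squares of smooth vector fields. To our knowledge, no general Weyl law was known for such operators, even on closed manifolds.
\end{remark}

\begin{remark}
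Formula \eqref{1-3} is equivalent to
\[ \lambda_k\sim (k/c_\Omega)^{2/\vartheta}\big(\tfrac2\vartheta\ln k\big)^{-2d/\vartheta}. \]
For H\"ormander operators, $|\cB(x,r)|\geq cr^{\tilde\nu}$ on $\overline\Omega$ by \cite{NSW}, so $\vartheta\leq\tilde\nu$. For analytic data, $(L)$ therefore holds with $\kappa=2d/\vartheta$, and these exponents are optimal. We do not address whether the growth restrictions in \cite{CCLL} can be removed.
\end{remark}

The proof has to deal with two difficulties. First, a general $A$ has no nilpotent approximation. We start instead from the inductive rescaling of Fefferman--Phong \cite{FP} (see also \cite{FS}). We show that the scaling charts can be chosen polynomial of bounded degree, and hence subanalytic in the centre and the radius.

Second, the boundary may contribute to the leading term, and the rescaled domains need not resemble half-spaces. Dirichlet problems are in general unstable under Hausdorff convergence of the complements \cite{CM}. We prove that they are stable in our setting, in the spirit of Mosco convergence \cite{Mos}. The normalized spectral density can then be approximated uniformly by subanalytic step functions, whose integrals have exact asymptotics. Subanalytic geometry and resolution of singularities were brought into this subject in \cite{CHT,CCL}.

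Section \ref{S2} collects the known results that we use. In Section \ref{S3} we construct the polynomial charts and estimate the boundary layer. Section \ref{S4} contains the stability result and the approximation of the spectral density. The main results are proved in Section \ref{S5}, and the examples are given in Section \ref{S6}.

\medskip
\noindent\textbf{\emph{Notations.}} The letters $c,C$ denote positive constants that may change from line to line, and $a\approx b$ means $cb\leq a\leq Cb$. We write $B_\rho=\{u\in\R^n:|u|<\rho\}$, and $\dist$ is the Euclidean distance. For a local diffeomorphism $\Phi$, we set $\Phi^*A=(D\Phi)^{-1}(A\circ\Phi)(D\Phi)^{-T}$.

\section{Preliminaries}\label{S2}

Near each point of $W$ there are analytic coordinates in which $dx$ is Lebesgue measure. We cover $\overline\Omega$ by finitely many closed cubes in such coordinates, each lying in the interior of a larger closed cube on which $(S)$ holds. Computations near $x\in\overline\Omega$ are made in the coordinates of the first cube that contains $x$. In particular, $A$ is regarded as a symmetric matrix.

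\subsection{Uniform estimates under H\"ormander's condition}

A Lipschitz curve $\gamma$ is subunit for $A$ if, for almost every $t$,
\[ \langle\gamma'(t),\xi\rangle^2\leq\langle A(\gamma(t))\xi,\xi\rangle\qquad\forall\xi. \]
The distance $\varrho(x,y)$ is the infimum of the times needed to join $x$ to $y$ by a subunit curve, and $\cB(x,r)=\{y:\varrho(x,y)<r\}$.

We regard the columns of a matrix function $P\geq0$ as vector fields $Z_j=\sum_iP_{ij}\partial_i$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{2-1}
|Z_jf|^2\leq\|P\|\,\langle P\nabla f,\nabla f\rangle.
\end{equation}
We say that $P$ satisfies $(H_M)$ if, at each point of $\overline{B_4}$, some $n$ commutators of the $Z_j$ of length at most $M$ have determinant at least $1/M$ in absolute value.

\begin{proposition}\label{prop2-1}
Let $P\geq0$ and $J\geq\frac12$ range over bounded subsets of $C^\infty(\overline{B_4})$, with $P$ satisfying $(H_M)$. Put $L=-J^{-1}\dv(JP\nabla)$. There is $\sigma\in(0,1)$ such that the following statements hold with uniform constants.
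\begin{enumerate}
\item[(a)] $\|f\|_{H^\sigma}^2\leq C\int(\langle P\nabla f,\nabla f\rangle+f^2)\,du$ for all $f\in C_0^\infty(B_3)$.
\item[(b)] Any $u,u'\in\overline{B_3}$ can be joined in $B_4$ by a curve subunit for $P$, in time at most $C|u-u'|^\sigma$.
\item[(c)] For open sets $U'\subset\subset U\subset B_3$ and $l\in\mathbb N$, there is $l'$ such that
\[ \|f\|_{C^l(U')}\leq C\sum_{i=0}^{l'}\|L^if\|_{L^2(U)}. \]
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{2-1}, parts (a) and (b) follow from H\"ormander's estimate and the quantitative Chow--Rashevskii theorem for the fields $Z_j$; see \cite{Hor,NSW,BB}. The constants in these theorems depend only on $M$ and on bounds for finitely many derivatives of the fields.

Part (c) follows from (a) as in Kohn--Nirenberg \cite{KN}. We recall why it is uniform. Let $L_0=JL$, and let $T$ be a symmetric scalar pseudodifferential operator of order $s$. Then
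\[ TL_0T=\tfrac12(T^2L_0+L_0T^2)-\tfrac12[T,[T,L_0]], \]
and the double commutator has order $2s$. Take for $T$ a mollified version of $\zeta(1-\Delta)^{s/2}\zeta$, with $\zeta\in C_0^\infty(U)$, and apply (a) to $Tf$. This gives
\[ \|\zeta^2f\|_{H^{s+\sigma}}\leq C(\|\zeta_1Lf\|_{H^s}+\|\zeta_1f\|_{H^s}) \]
for any cutoff $\zeta_1$ equal to $1$ near the support of $\zeta$. Iteration and the Sobolev embedding give (c).
\end{proof}

\subsection{Subanalytic geometry}

We call a set or a map \emph{definable} if it is globally subanalytic, that is, definable in the o-minimal structure $\R_{\rm an}$. Bounded subanalytic sets are definable, and so are restrictions of analytic functions to compact cubes. A definable family is the family of fibres of a definable set. We use four facts.
\begin{enumerate}
\item[(T1)] (See \cite{DM}.) Definability is preserved by first-order formulas. A definable family of non-empty sets has a definable section. The boundary of a definable subset of $\R^l$ has dimension less than $l$, and so does the discontinuity set of a definable function on such a subset. A compact definable subset of $\R^n$ of dimension at most $n-1$ is an analytic hypersurface outside a compact definable subset of dimension at most $n-2$.
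\item[(T2)] (See \cite[Chapter 5]{YC}.) Let $(E_t)$ be a definable family of subsets of a fixed bounded set in $\R^l$, with $\dim E_t\leq j$. For $0<\delta\leq1$, the $\delta$-neighbourhood of $E_t$ has measure at most $C\delta^{l-j}$, where $C$ is independent of $t$.
\item[(T3)] (See \cite{LS}.) A Hausdorff limit of uniformly bounded compact sets taken from one definable family is definable.
\item[(T4)] (See \cite{CLR}, combined with Puiseux expansions.) Let $g(x,r)\geq0$ be definable, with $\int g(x,r)\,dx<\infty$ for small $r>0$. Then either this integral vanishes for all small $r$, or it is asymptotic to $cr^a|\ln r|^b$ as $r\to0$, where $c>0$, $a\in\mathbb Q$ and $b$ is a non-negative integer.
\end{enumerate}

\section{Polynomial scaling charts}\label{S3}

In this section $A$ is smooth and satisfies $(S)$.

\subsection{The blow-up construction}

We call a sequence of maps \emph{$C^\infty$-bounded} if the maps are defined on a common neighbourhood of the origin and each derivative, including that of order zero, is uniformly bounded there. The neighbourhood may be shrunk finitely many times. The next lemma is a sequential version of the induction in \cite{FP}.

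\begin{lemma}\label{lem3-1}
Let $r_k\to0^+$, and let $A_k$ be a $C^\infty$-bounded sequence of symmetric matrix functions with $A_k\geq r_k^\ell I$ for some integer $\ell$. Along a subsequence, there is a $C^\infty$-bounded sequence of injective maps $\Theta_k$, with $\Theta_k(0)=0$, such that:
\begin{enumerate}
\item[(i)] $|\det D\Theta_k|=j_ke^{h_k}$, where $h_k$ is $C^\infty$-bounded, $h_k(0)=0$, and the constants $j_k$ satisfy $j_k\geq r_k^{\ell'}$ for some integer $\ell'$;
\item[(ii)] $(\Theta_k^*A_k)(r_ku)\to P(u)$ in $C^\infty_{\rm loc}(\R^n)$, where $P$ is a polynomial matrix whose columns satisfy H\"ormander's condition at every point.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being empty. We omit the index $k$.

\textbf{Step 1.} Put $\delta=\|A(0)\|^{1/2}$, so that $r^{\ell/2}\leq\delta\leq C$. Choose an orthogonal matrix $O$ such that
\[ A'(y)=\delta^{-2}O^TA(\delta Oy)O \]
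satisfies $A'_{11}(0)=\|A'(0)\|=1$. The derivatives of $A'$ of order at least two are bounded on a fixed ball. Since $\langle A'(y)\xi,\xi\rangle\geq0$ on that ball, Taylor's formula also bounds the first derivatives at $0$. Hence $A'$ is $C^\infty$-bounded, and $A'_{11}\geq\frac12$ on a fixed ball.

\textbf{Step 2.} Let $Y=\sum_j(A'_{1j}/A'_{11})\partial_j$ and $\Psi(t,z)=e^{tY}(0,z)$, where $z\in\R^{n-1}$. The maps $\Psi$ and $\Psi^{-1}$ are $C^\infty$-bounded, and $\det D\Psi(0)=1$. We have $t=y_1$ and $Yz_j=0$. Therefore $\Psi^*A'$ is block diagonal:
\[ \Psi^*A'=a(t,z)\oplus G(t,z),\qquad a(0)=1,\qquad G\geq cr^\ell I\geq r^{\ell+1}I. \]

\textbf{Step 3.} Put $\overline G(z)=\int_0^1G(rs,z)\,ds$. For a unit vector $\xi$, the positive function $g(s)=\langle G(rs,z)\xi,\xi\rangle$ differs on $[-1,1]$ by $O(r^{\ell+1})$ from a polynomial of degree at most $\ell$. All norms on such polynomials are equivalent, and $\int_0^1g\geq r^{\ell+1}$. It follows that
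\begin{equation}\label{3-1}
G(rs,z)\leq C\,\overline G(z)\qquad\mbox{for }|s|\leq1.
\end{equation}

\textbf{Step 4.} Apply the induction hypothesis to $\overline G$. It gives maps $\Theta'$ and a limit $\overline P$. Define
\[ \Theta(t,z)=\delta O\,\Psi(t,\Theta'(z)). \]
Property (i) follows from the chain rule. By (i) and Cramer's rule, $j^2\Theta^*A$ is $C^\infty$-bounded. The derivatives of order $l$ of $u\mapsto(\Theta^*A)(ru)$ are thus $O(r^{l-2\ell'})$. So this function differs from its Taylor polynomial of degree $2\ell'$ by $O(r)$ in $C^\infty_{\rm loc}$. It is bounded on $B_1$ by \eqref{3-1}. Hence a subsequence converges to a polynomial matrix
\[ P=1\oplus\widetilde P(u_1,u'),\qquad\mbox{with}\qquad\int_0^1\widetilde P(s,u')\,ds=\overline P(u'). \]

Let $\mathcal M$ be the $C^\infty$-module spanned by the columns of $P$ and their commutators. It is closed under brackets and contains $\partial_1$. So it contains all $u_1$-derivatives of the columns of $\widetilde P$. The finite Taylor formula
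\[ \widetilde P(s,u')=\sum_i\frac{(s-u_1)^i}{i!}\,\partial_1^i\widetilde P(u_1,u') \]
shows that $\mathcal M$ contains the columns of $\overline P$. By the induction hypothesis, $\mathcal M$ has rank $n$ everywhere.
\end{proof}

\subsection{Charts of bounded degree}

We take the integer $M$ so large that all the images below lie in the enlarged coordinate cubes.

\begin{definition}
Let $x\in\overline\Omega$ and $0<r\leq M^{-2}$. An \emph{$M$-chart at $(x,r)$} is a polynomial map $\Phi$ of degree at most $M$, with $\Phi(0)=x$, that has the following properties on $\overline{B_4}$:
\begin{enumerate}
\item[(C1)] $\Phi$ is injective, $\|D\Phi\|\leq Mr$, and $v:=|\det D\Phi(0)|\geq r^M$;
\item[(C2)] $J:=|\det D\Phi|/v$ satisfies $|J-1|\leq Mr$;
\item[(C3)] $P:=r^2\Phi^*A$ satisfies $\|P\|\leq M$;
\item[(C4)] $P$ satisfies $(H_M)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem3-2}
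Under (C1)--(C3), we have $J=1+O(r)$ and $P=P^0+O(r)$ in $C^\infty(\overline{B_4})$. Here $P^0$ is a polynomial matrix whose degree and coefficients are bounded independently of $x,r,\Phi$.
\end{lemma}

\begin{proof}
Both $(\Phi-x)/r$ and $(J-1)/r$ are bounded polynomials of bounded degree. Also,
\[ J^2P=r^2v^{-2}\operatorname{adj}(D\Phi)\,(A\circ\Phi)\operatorname{adj}(D\Phi)^T. \]
Replace $A$ by its Taylor polynomial of degree $2M$ at $x$. This changes $A\circ\Phi$ by $O(r^{2M+1})$ in $C^\infty$, and so it changes $J^2P$ by $O(r)$. The resulting polynomial $P^0$ is bounded by (C3), and the lemma follows.
\end{proof}

\begin{proposition}\label{prop3-1}
There is $M$ such that an $M$-chart $\Phi_{x,r}$ exists at every $(x,r)\in\overline\Omega\times(0,M^{-2}]$. If $A$ is analytic and $\Omega$ is subanalytic, the coefficients of $\Phi_{x,r}$ can be chosen definable in $(x,r)$.
\end{proposition}

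\begin{proof}
Suppose that for every large $k$ there is a pair $(x_k,r_k)$, with $r_k\leq k^{-2}$, that has no $k$-chart. We may assume that all the $x_k$ are assigned to the same cube. By $(S)$, there is $q>2$ such that $\|f\|_{L^q}^2\leq C(\cE(f)+\|f\|_{L^2}^2)$ for $f$ supported in the enlarged cube. Fix an integer $Q>2q/(q-2)$ and let $\ell=3Q$.

Apply Lemma \ref{lem3-1} to $A(x_k+\cdot)+r_k^\ell I$, and put $\Phi(u)=x_k+\Theta_k(r_ku)$. We again omit $k$. On $\overline{B_5}$ we have
\[ \|D\Phi\|\leq Cr,\qquad J=1+O(r),\qquad r^2\Phi^*(A+r^\ell I)\to P. \]

Test the $L^q$ inequality with $\chi\circ\Phi^{-1}$, where $0\neq\chi\in C_0^\infty(B_1)$. This gives $v^{2/q}\leq Cr^{-2}v$, so $v\geq r^Q$ for large $k$. Consequently $\|(D\Phi)^{-1}\|\leq Cr^{-Q}$, and $r^2\Phi^*(r^\ell I)\to0$. Hence $r^2\Phi^*A\to P$ uniformly.

Since $\Phi$ is injective on $B_5$, the set $\Phi(B_5)$ contains a ball of radius $cr^Q$ about each point of $\Phi(\overline{B_4})$. On such a ball, $\Phi^{-1}$ has Lipschitz constant at most $Cr^{-Q}$. Therefore
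\begin{equation}\label{3-2}
|\Phi(u)-\Phi(u')|\geq cr^Q|u-u'|\qquad\forall u,u'\in\overline{B_4}.
\end{equation}

Let $\widetilde\Phi$ be the Taylor polynomial of $\Phi$ at $0$ of degree $\ell$. Then $\|\widetilde\Phi-\Phi\|_{C^1(\overline{B_4})}=O(r^{3Q+1})$. By \eqref{3-2}, $\widetilde\Phi$ is injective on $\overline{B_4}$. Its normalized Jacobian is $1+O(r)$, and $r^2\widetilde\Phi^*A\to P$ uniformly. So $\widetilde\Phi$ satisfies (C1)--(C3) with a fixed $M$. By Lemma \ref{lem3-2}, the convergence holds in $C^\infty$. After enlarging $M$, property (C4) therefore holds for large $k$. Then $\widetilde\Phi$ is a $k$-chart once $k\geq M$, a contradiction.

In the analytic case, (C1)--(C4) are definable conditions on $x$, $r$ and the finitely many coefficients of $\Phi$. The last assertion follows from (T1).
\end{proof}

From now on we fix these charts. We write $v(x,r)$, $J_{x,r}$ and $P_{x,r}$ for the associated objects, and put $\tau=M^{-1/2}$. By Lemma \ref{lem3-2}, Proposition \ref{prop2-1} applies uniformly to $(P_{x,r},J_{x,r})$. In the chart, $r^2\cL$ becomes $-J_{x,r}^{-1}\dv(J_{x,r}P_{x,r}\nabla)$. We also set
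\[ D_{x,r}=B_3\cap\Phi_{x,r}^{-1}(\Omega),\qquad K_{x,r}=\overline{B_3}\setminus D_{x,r}. \]

\subsection{Subunit balls and the boundary layer}

A curve that is subunit for $P_{x,r}$ has Euclidean speed at most $1/\tau$. Together with Proposition \ref{prop2-1}(b), this gives
\begin{align}
\cB(\Phi_{x,r}(u),\tau\eta r)&\subset\Phi_{x,r}(u+B_\eta) &&\mbox{for }|u|\leq1,\ 0<\eta\leq1,\label{3-3}\\
\Phi_{x,r}(B_\eta)&\subset\cB(x,C\eta^\sigma r) &&\mbox{for }0<\eta\leq3.\label{3-4}
\end{align}
In particular, $|\cB(x,\tau r)|$ and $|\cB(x,\tau r/2)|$ are both comparable to $v(x,r)$. Hence, for $x\in\overline\Omega$ and small $r$,
\begin{equation}\label{3-5}
|\cB(x,2r)|\leq C|\cB(x,r)|,\qquad|\cB(x,r)|\approx v(x,r).
\end{equation}

\begin{lemma}\label{lem3-3}
Let $\Omega$ be subanalytic. There are $C,\gamma>0$ such that, for all small $r$ and all $0<\epsilon\leq\tau$,
\[ \int_{\Omega\setminus\Omega_{\epsilon r}}f^2\,dx\leq C\epsilon^\gamma\big(\|f\|_{L^2}^2+r^2\cE(f)\big)\qquad\forall f\in H^1_{A,0}(\Omega). \]
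\end{lemma}

\begin{proof}
Choose a maximal $\tau r$-separated set $\{x_i\}$ in $(\Omega,\varrho)$, and write $\Phi_i=\Phi_{x_i,r}$. By \eqref{3-3}, the sets $\Phi_i(B_1)$ cover $\Omega$. By \eqref{3-4} and \eqref{3-5}, the sets $\Phi_i(B_2)$ have bounded overlap.

Let $Y_i=B_1\cap\Phi_i^{-1}(\Omega\setminus\Omega_{\epsilon r})$. By \eqref{3-3}, each point of $Y_i$ lies within $\epsilon/\tau$ of $\partial K_{x_i,r}$. The charts have bounded degree, so these boundaries belong to one definable family, whether or not $A$ is analytic. Thus $|Y_i|\leq C\epsilon$ by (T2).

Let $\chi\in C_0^\infty(B_2)$ equal $1$ on $B_1$. Apply H\"older's inequality, the Sobolev embedding and Proposition \ref{prop2-1}(a) to $\chi\cdot(f\circ\Phi_i)$. With $\gamma=2\sigma/n$, we obtain
\[ \int_{\Phi_i(Y_i)}f^2\,dx\leq C\epsilon^\gamma\int_{\Phi_i(B_2)}\big(f^2+r^2\langle A\nabla f,\nabla f\rangle\big)\,dx. \]
Summing over $i$ proves the lemma.
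\end{proof}

\section{Stability of the rescaled Dirichlet problems}\label{S4}

In this section $A$ is analytic, $\Omega$ is subanalytic, and the charts are definable. Let $L_{x,r}$ be the Dirichlet operator on $L^2(D_{x,r},J_{x,r}\,du)$ associated with the form $\int\langle P_{x,r}\nabla f,\nabla f\rangle J_{x,r}\,du$. Bounded functions of a Dirichlet operator act on $L^2(B_3)$ by restriction to its domain and extension by zero.

\subsection{Convergence of resolvents}

Let $x_k\in\Omega$ and $r_k\to0$, and abbreviate the index $(x_k,r_k)$ by $k$. By Lemma \ref{lem3-2} and compactness, along a subsequence
\begin{equation}\label{4-1}
P_k\to P\ \mbox{ and }\ J_k\to1\ \mbox{ in }C^\infty(\overline{B_4}),\qquad K_k\to K\ \mbox{ in the Hausdorff metric}.
\end{equation}
The limit $P$ is polynomial and satisfies $(H_M)$. Put $D=B_3\setminus K$, and let $L$ be the Dirichlet realization of $-\dv(P\nabla)$ on $D$.

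\begin{proposition}\label{prop4-1}
Under \eqref{4-1}, $(L_k+1)^{-1}\to(L+1)^{-1}$ strongly on $L^2(B_3)$.
\end{proposition}

\begin{proof}
By density, it suffices to consider $f_k=(L_k+1)^{-1}h$ with $h\in C_0^\infty(B_3)$.

\textbf{Step 1: the limit equation.} We have $\int\langle P_k\nabla f_k,\nabla f_k\rangle\leq C$, and $|f_k|\leq\|h\|_\infty$ by the weak maximum principle. By Proposition \ref{prop2-1}(a), a subsequence converges in $L^2(B_3)$ to a bounded function $f$.

Every compact subset of $D$ lies in $D_k$ for large $k$. So $f_k\to f$ in $C^\infty_{\rm loc}(D)$ by Proposition \ref{prop2-1}(c), and
\begin{equation}\label{4-2}
-\dv(P\nabla f)+f=h\quad\mbox{in }D,\qquad\int_D\langle P\nabla f,\nabla f\rangle\,du<\infty.
\end{equation}
The set $K\setminus K_k$ lies in an $o(1)$-neighbourhood of $\partial K_k$. By (T2) its measure tends to zero, so $f=0$ almost everywhere on $K$.

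It remains to prove that $f\in H^1_{P,0}(D)$. Then \eqref{4-2} gives $f=(L+1)^{-1}h$, and the whole sequence converges.

\textbf{Step 2: the exceptional set.} By (T3), $\Sigma=\partial K$ is definable, of dimension at most $n-1$. Consider the points of its hypersurface part at which all columns of $P$ are tangent to $\Sigma$. They form a definable set. This set has empty relative interior, because otherwise all commutators would be tangent there too, contrary to $(H_M)$.

Hence there is a compact definable set $E\subset\Sigma$, with $\dim E\leq n-2$, that has the following property. Near each $z\in\Sigma\setminus E$, the set $\Sigma$ is an analytic hypersurface transversal to some column of $P$.

\textbf{Step 3: decay near $\Sigma\setminus E$.} We claim that each $z\in\Sigma\setminus E$ has a neighbourhood $U$ such that
\begin{equation}\label{4-3}
\int_{U\cap\{\dist(\cdot,\Sigma)<\delta\}}f^2\,du\leq C\delta^2\qquad\mbox{for all small }\delta>0.
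\end{equation}
Choose analytic coordinates $(y',y_n)$ centred at $z$, in which $\Sigma=\{y_n=0\}$. Let $Z$ be the transversal column of $P$, and let $Z^k$ be the corresponding column of $P_k$. On a small fixed box containing $\{|y'|\leq2\rho,\ y_n=0\}$ in its interior, we have $|Z^ky_n|\geq c$ for large $k$. We first show that most integral curves of $Z^k$ in this box meet $K_k$.

Choose $\delta_k\to0^+$ so that every point $(y',0)$ with $|y'|\leq\rho$ lies within $\delta_k$ of $K_k$ in these coordinates. Put
\[ \Gamma_k=\{y':|y'|<2\rho,\ (y',s)\in K_k\mbox{ for some }|s|\leq\delta_k\}, \]
and let $g_k(y')$ be the least such $s$. Let $F_k$ be the union of $\partial\Gamma_k$ and the discontinuity set of $g_k$. The sets $F_k\subset\R^{n-1}$ belong to one definable family, with parameters $(x_k,r_k,\delta_k)$, and have dimension at most $n-2$.

Call $y'$ \emph{good} if $|y'|<\rho$ and $\dist(y',F_k)>\sqrt{\delta_k}$. By (T2), the remaining points of $\{|y'|<\rho\}$ have measure $O(\sqrt{\delta_k})$.

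Let $y'$ be good. The ball of radius $\sqrt{\delta_k}$ about $y'$ meets $\Gamma_k$ and misses $F_k$. So $g_k$ is defined and continuous on the whole ball. For $|t|\leq C\delta_k$, the curve
\[ t\mapsto\Xi_k(y',t):=e^{tZ^k}(y',0) \]
stays above this ball and crosses the strip $|y_n|\leq\delta_k$. By the intermediate value theorem it meets the graph of $g_k$, which lies in $K_k$.

Fix a small $\delta$ and take $k$ so large that $C\delta_k<\delta$. For $\psi\in C_0^\infty(D_k)$ and good $y'$, the function $\psi\circ\Xi_k(y',\cdot)$ has a zero in $(-\delta,\delta)$. Therefore
\[ \int_{-\delta}^\delta|\psi\circ\Xi_k|^2\,dt\leq4\delta^2\int_{-\delta}^\delta|(Z^k\psi)\circ\Xi_k|^2\,dt. \]
The maps $\Xi_k$ converge in $C^1$ to a diffeomorphism $\Xi$ that sends $\{t=0\}$ into $\Sigma$. Integrate over the good $y'$ and use \eqref{2-1}. By density, the resulting inequality applies to $f_k$. The other $y'$ contribute $o(1)$, because $f_k$ is uniformly bounded. Hence
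\[ \int_{\Xi_k(\{|y'|<\rho,\ |t|<\delta\})}f_k^2\,du\leq C\delta^2+o(1). \]
Letting $k\to\infty$ gives \eqref{4-3}.

\textbf{Step 4: the boundary condition.} Let $\omega:\R\to[0,1]$ be Lipschitz, with $\omega=0$ on $(-\infty,\frac12]$ and $\omega=1$ on $[1,\infty)$. On $D$, define
\[ f_\eta=f\,\omega\big(\dist(\cdot,E)/\eta\big),\qquad f_{\eta,\delta}=f_\eta\,\omega\big(\dist(\cdot,\Sigma)/\delta\big), \]
with $f_\eta=f$ if $E=\varnothing$. Each $f_{\eta,\delta}$ is Lipschitz and compactly supported in $D$.

For fixed $\eta$, finitely many of the neighbourhoods from Step 3 cover $\Sigma\cap\{\dist(\cdot,E)\geq\eta/2\}$. By \eqref{4-2} and \eqref{4-3}, $f_{\eta,\delta}$ stays bounded in $H^1_{P,0}(D)$ as $\delta\to0$. Weak compactness gives $f_\eta\in H^1_{P,0}(D)$. Next, by (T2),
\[ \int_D\langle P\nabla f_\eta,\nabla f_\eta\rangle\,du\leq C+C\eta^{-2}\|f\|_\infty^2\,|\{\dist(\cdot,E)<\eta\}|\leq C. \]
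Letting $\eta\to0$ and using weak compactness again, we obtain $f\in H^1_{P,0}(D)$.
\end{proof}

\subsection{Approximation of the spectral density}

Let $\phi$ be a real even Schwartz function whose Fourier transform is supported in $[-\tau,\tau]$. For $x\in\Omega$, define
\[ F_\phi(x,r)=v(x,r)\sum_k\phi(r\sqrt{\lambda_k})\,\varphi_k(x)^2. \]

\begin{lemma}\label{lem4-1}
$F_\phi(x,r)$ is the value at $(0,0)$ of the kernel of $\phi(\sqrt{L_{x,r}})$ with respect to $J_{x,r}\,du$. If $B_\epsilon\subset D_{x,r}$, this kernel is bounded and Lipschitz on $B_{\epsilon/2}\times B_{\epsilon/2}$, with constants independent of $(x,r)$.
\end{lemma}

\begin{proof}
The operators $L_{x,r}^i\phi(\sqrt{L_{x,r}})L_{x,r}^j$ are uniformly bounded for each $i,j$. The second assertion follows by applying Proposition \ref{prop2-1}(c) in each variable.

For the first assertion, let $f\in C_0^\infty(D_{x,r}\cap B_1)$ and $w(t)=\cos(t\sqrt{L_{x,r}})f$. For a unit vector $e$ and $\alpha>0$, the energy
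\[ H(t)=\int \exp(2\alpha\,u\cdot e)\big(w_t^2+\langle P_{x,r}\nabla w,\nabla w\rangle\big)J_{x,r}\,du \]
satisfies $|H'|\leq2\alpha\sqrt M\,H$. Letting $\alpha\to\infty$, we find that $w(t)$ is supported in $\overline{B_2}$ for $|t|\leq\tau$.

For these $t$, the function $w(t)\circ\Phi_{x,r}^{-1}$, extended by zero, solves the wave equation for the Dirichlet operator $r^2\cL$ on $\Omega$. By uniqueness it equals $\cos(tr\sqrt\cL)(f\circ\Phi_{x,r}^{-1})$. Now integrate against $\widehat\phi(t)/2\pi$ and use $dx=vJ\,du$.
\end{proof}

For $0<\epsilon\leq1$, consider the definable family of sets
\[ T_{\epsilon,r}=\{x\in\Omega:\Phi_{x,r}(B_\epsilon)\subset\Omega\}. \]
By \eqref{3-3} and \eqref{3-4},
\begin{equation}\label{4-4}
\Omega_{C\epsilon^\sigma r}\subset T_{\epsilon,r}\subset\Omega_{\tau\epsilon r}.
\end{equation}

\begin{proposition}\label{prop4-2}
Let $b\in C(\overline\Omega)$, $0<\epsilon\leq1$ and $\eta>0$. There is a definable function $g(x,r)$, taking finitely many values, such that for all small $r$,
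\[ |b(x)F_\phi(x,r)-g(x,r)|\leq\eta\qquad\forall x\in T_{\epsilon,r}. \]
\end{proposition}

\begin{proof}
Suppose that $x_k\in T_{\epsilon,r_k}$ and that \eqref{4-1} holds. By Proposition \ref{prop4-1}, the self-adjoint contractions $J_k^{1/2}(L_k+1)^{-1}J_k^{-1/2}$ on $L^2(B_3)$ converge strongly to $(L+1)^{-1}$. The function $s\mapsto\phi(\sqrt{1/s-1})$ extends continuously to $[0,1]$, with value $0$ at $0$. Hence
\[ J_k^{1/2}\phi(\sqrt{L_k})J_k^{-1/2}\to\phi(\sqrt L)\quad\mbox{strongly}. \]
By Lemma \ref{lem4-1} and the Arzel\`a--Ascoli theorem, the kernels converge uniformly near $(0,0)$. Thus $F_\phi(x_k,r_k)$ converges to a number that depends only on $(P,K)$.

Let $(u_i)$ be a dense sequence in $\overline{B_4}$. For each large integer $l$, consider the bounded definable functions
\[ x,\qquad P_{x,r}(u_i),\qquad\dist(u_i,K_{x,r})\qquad(1\leq i\leq l). \]
Partition $\{(x,r):0<r<1/l,\ x\in T_{\epsilon,r}\}$ into finitely many definable pieces, on each of which all these functions oscillate by at most $1/l$.

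We claim that, for some $l$, the oscillation of $bF_\phi$ on every piece is at most $\eta$. Otherwise, for each $l$ we can choose two points in one piece at which the values of $bF_\phi$ differ by more than $\eta$. Along a subsequence, the two resulting sequences satisfy \eqref{4-1} with the same $P$ and $K$, and their centres have the same limit. This contradicts the first paragraph.

For such an $l$, let $g$ equal, on each piece, the value of $bF_\phi$ at one of its points.
\end{proof}

\section{Proofs of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{S5}

\subsection{Proof of Theorem \ref{thm2}}

\textbf{Upper bound.} By Lemma \ref{lem3-3}, we can fix $\epsilon>0$ such that $\int_{\Omega_{\epsilon r}}\varphi_k^2\geq\frac12$ whenever $\lambda_k\leq r^{-2}$. By \eqref{3-4}, there is $\epsilon'>0$ such that $\Phi_{x,r}(B_{\epsilon'})\subset\Omega$ for all $x\in\Omega_{\epsilon r}$.

If $f$ lies in the span of these eigenfunctions, then $\|(r^2\cL)^if\|_{L^2}\leq\|f\|_{L^2}$. Proposition \ref{prop2-1}(c) gives $|f(x)|^2\leq Cv(x,r)^{-1}\|f\|_{L^2}^2$ on $\Omega_{\epsilon r}$. Take the supremum over $f$ and use \eqref{3-5}. We obtain
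\[ \tfrac12N(r^{-2})\leq\int_{\Omega_{\epsilon r}}\sum_{\lambda_k\leq r^{-2}}\varphi_k(x)^2\,dx\leq CV(\epsilon r). \]

\textbf{Lower bound.} Let $x_1,\ldots,x_l$ be a maximal $r$-separated set in $(\Omega_r,\varrho)$. The balls $\cB(x_i,r)$ cover $\Omega_r$, so $V(r)\leq Cl$ by \eqref{3-5}.

The balls $\cB(x_i,r/2)$ are disjoint and lie in $\Omega$. By \eqref{3-4}, they contain $\Phi_{x_i,r}(B_\eta)$ for some fixed $\eta>0$. Take $0\neq\chi\in C_0^\infty(B_\eta)$. The functions $\chi\circ\Phi_{x_i,r}^{-1}$ have disjoint supports and Rayleigh quotients at most $Cr^{-2}$. Hence $l\leq N(Cr^{-2})$. Since $V$ is non-increasing, \eqref{1-4} follows.

\textbf{The analytic case.} Fix $\epsilon_0$ so small that \eqref{4-4} gives $\Omega_r\subset T_{\epsilon_0,r}$. Then
\[ cV(r)\leq\int_{T_{\epsilon_0,r}}\frac{dx}{v(x,r)}\leq CV(\tau\epsilon_0r). \]
The middle term is positive for small $r$. By (T4), it is asymptotic to a positive multiple of
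\[ R(r):=r^{-\vartheta}|\ln r|^d, \]
with $\vartheta\in\mathbb Q$ and $d$ a non-negative integer. Combining this with \eqref{1-4}, we get
\begin{equation}\label{5-1}
N(r^{-2})\approx V(r)\approx R(r).
\end{equation}
Finally, $|\cB(x,r)|\leq Cr^n$ and $|\Omega_r|\to|\Omega|$, so $\vartheta\geq n$. By \eqref{5-1}, these are necessarily the exponents in \eqref{1-3}, which we prove next. \qed

\subsection{Proof of Theorem \ref{thm1}}

Fix $b\in C(\overline\Omega)$ with $b\geq0$. Define positive measures on $[0,\infty)$ by
\[ \mu_r=\frac1{R(r)}\sum_k\Big(\int_\Omega b\,\varphi_k^2\,dx\Big)\,\delta_{r\sqrt{\lambda_k}}. \]
By \eqref{5-1}, for all small $r$,
\begin{equation}\label{5-2}
\mu_r([0,t])\leq C\,\frac{N(t^2r^{-2})}{R(r)}\leq Ct^{\vartheta+1}\qquad\forall t\geq1.
\end{equation}

\textbf{Step 1.} Let $\phi$ be as in Section \ref{S4}. We show that $\int\phi\,d\mu_r$ converges as $r\to0$. For small $\epsilon$, put
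\[ I_\epsilon(r)=\frac1{R(r)}\int_{T_{\epsilon,r}}b(x)F_\phi(x,r)\,\frac{dx}{v(x,r)}. \]
Lemma \ref{lem3-3}, \eqref{4-4} and \eqref{5-2} give
\begin{equation}\label{5-3}
\Big|\int\phi\,d\mu_r-I_\epsilon(r)\Big|\leq\frac{C\epsilon^{\sigma\gamma}}{R(r)}\sum_k|\phi(r\sqrt{\lambda_k})|\,(1+r^2\lambda_k)\leq C\epsilon^{\sigma\gamma}.
\end{equation}

By \eqref{4-4} and \eqref{5-1}, we have $\int_{T_{\epsilon,r}}v^{-1}dx\leq C_\epsilon R(r)$. Let $g$ be the step function of Proposition \ref{prop4-2}. The integral of $v^{-1}$ over each of its level sets in $T_{\epsilon,r}$ is $O(R(r))$. By (T4), the quotient of this integral by $R(r)$ has a finite limit.

Thus $I_\epsilon(r)$ differs by at most $C_\epsilon\eta$ from a function that converges as $r\to0$. Since $\eta$ is arbitrary, $I_\epsilon(r)$ converges. Since $\epsilon$ is arbitrary, \eqref{5-3} shows that $\int\phi\,d\mu_r$ converges.

\textbf{Step 2.} For $a>0$, we have
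\begin{equation}\label{5-4}
\int\phi(s)\,d\mu_{ar}(s)=\frac{R(r)}{R(ar)}\int\phi(as)\,d\mu_r(s),\qquad\frac{R(r)}{R(ar)}\to a^\vartheta.
\end{equation}
Taking $a$ small, we extend Step 1 to all even Schwartz functions with compactly supported Fourier transform. These are dense in the even Schwartz functions. By \eqref{5-2}, $\int\phi\,d\mu_r$ therefore converges for every even Schwartz function $\phi$. So $\mu_r$ converges vaguely to a measure $\mu$.

By \eqref{5-4}, $\mu([0,t])=a^\vartheta\mu([0,t/a])$ for all $a,t>0$. Hence $\mu([0,t])=c(b)\,t^\vartheta$ for some constant $c(b)\geq0$. In particular $\mu$ has no atom at $1$, and
\[ \frac1{R(r)}\sum_{\lambda_k\leq r^{-2}}\int_\Omega b\,\varphi_k^2\,dx=\mu_r([0,1])\to c(b). \]
By \eqref{5-1}, $c(1)>0$. Taking $b=1$ and $r=\lambda^{-1/2}$ gives \eqref{1-3}, with $c_\Omega=2^{-d}c(1)$. For general $b$, the averages $N(\lambda)^{-1}\sum_{\lambda_k\leq\lambda}\int b\,\varphi_k^2$ converge to $c(b)/c(1)$. This is the asserted weak convergence. \qed

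\subsection{Proof of Corollary \ref{cor1}}

If the columns of $A$ satisfy H\"ormander's condition everywhere, then $(S)$ follows from \eqref{2-1} and \cite{Hor}. Theorem \ref{thm1} then applies.

Suppose instead that the condition fails at some point. By Nagano's theorem \cite{Nag}, a Lie algebra of analytic vector fields has an integral submanifold through every point. So there are local coordinates $(y,z)$, with $z\in\R^l$ and $l\geq1$, in which all columns of $A$ are tangent to $\{z=0\}$. The non-negative functions $\langle A\,dz_i,dz_i\rangle$ vanish on $\{z=0\}$, and so they are $O(|z|^2)$.

For a fixed cutoff $\chi\neq0$, the functions $\chi(y,z/t)$ therefore have bounded Rayleigh quotients as $t\to0$. After normalization in $L^2$, they tend weakly to zero. Hence the spectrum is not discrete. \qed

\section{Two examples}\label{S6}

In the first example, the leading term is produced by a single characteristic boundary point.

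\begin{example}
On $\R^3$, take $X=(\partial_x,\ x^2\partial_y,\ y^3\partial_z)$. For an integer $l\geq1$, let
\[ \Omega=\{x^2+(y-1)^2+z^{2l}<1\}. \]
This is a convex domain with analytic boundary, and the origin is a characteristic point. Put $s=|x|+r$. The volume formula of Nagel--Stein--Wainger \cite{NSW} gives
\[ |\cB((x,y,z),r)|\approx r^3s^2(|y|+rs^2)^3. \]

If $(x,y,z)\in\Omega_r$, then moving in the $x$-direction shows that $s^2+z^{2l}\leq2y$. Hence
\[ V(r)\leq Cr^{-3}\int_{-1}^1s^{-2}\int_{s^2/2}^\infty y^{-3+\frac1{2l}}\,dy\,dx\leq Cr^{-8+\frac1l}. \]
Conversely, for small $r$ the box
\[ \{|x|\leq r,\ 100r^2\leq y\leq200r^2,\ |z|\leq r^{1/l}\} \]
lies in $\Omega_r$. It has measure comparable to $r^{3+1/l}$, and $|\cB(\cdot,r)|\approx r^{11}$ on it. Therefore $V(r)\approx r^{-8+1/l}$, and Theorems \ref{thm1} and \ref{thm2} give
\[ N(\lambda)\sim c_\Omega\,\lambda^{4-\frac1{2l}}. \]
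The exponent thus depends on the order of contact of $\partial\Omega$ with the $z$-axis.

Now let $l=1$, so that $\Omega$ is a Euclidean ball and $N(\lambda)\sim c_\Omega\lambda^{7/2}$. The set $\{r^3\leq y\leq2r^3,\ x^2+z^2\leq r^3\}$ lies in $\Omega$ and has measure $\pi r^6$. On it, $|\cB(\cdot,r)|\approx r^{14}$. So the integral in \eqref{1-2} is at least $c\lambda^4$, and \eqref{1-2} fails. This does not conflict with \cite{CCL}, where the origin is an interior point.
\end{example}

The second example lies outside the theory of sums of squares.

\begin{example}
Let
\[ a(x)=\sum_{i=1}^3x_i^6-\sum_{i\neq j}x_i^4x_j^2+3x_1^2x_2^2x_3^2 \]
be Robinson's form. It is non-negative and vanishes on ten lines through the origin, and no non-zero cubic form vanishes on all ten (see \cite{Rez}). On $\R^3\times\R$, consider
\[ \cL=-\Delta_x-a(x)\partial_y^2. \]
Its columns satisfy H\"ormander's condition, so Theorem \ref{thm1} applies on every non-empty bounded subanalytic open set.

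Suppose that, near the origin, the symbol of $\cL$ were comparable to $\sum_i\langle X_i,\xi\rangle^2$ for finitely many smooth fields $X_i$. Let $b_i(x)$ be the $\partial_y$-coefficient of $X_i$ at $y=0$. Then $\sum_ib_i^2\approx a$. So each $b_i$ is $O(|x|^3)$ and vanishes on the ten lines. Its cubic Taylor polynomial is therefore zero, and $\sum_ib_i^2=O(|x|^8)$. This contradicts $a(t,0,0)=t^6$.
\end{example}

\end{document}
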